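\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newenvironment{proof}{\noindent{\bf Proof }}{\hfill$\Box$\par\medskip}
\numberwithin{theorem}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\git}{/\!\!/}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
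\DeclareMathOperator{\Det}{det}

\begin{document}
\pagestyle{plain}

\title{The stringy invariants of GIT quotients\\
and the number of their rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Manin's asymptotic formula, over any number field, for the
projective anticanonical GIT quotient of a representation of a connected
reductive group in which every summand occurs often enough. Strictly
semistable points are allowed. The leading constant is a finite sum of Euler
products. The local factors of one of them are the stringy point counts, and
the others are its twists by the Brauer group of the smooth locus.
\end{abstract}

\section{Statement of the main result}

The stringy E-function is Batyrev's substitute for the Hodge polynomial of a
singular variety \cite{Bat}. It has its origin in $p$-adic integration, and
this paper is about the counting problem to which it belongs.

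Let $X$ be a log-terminal variety of dimension $d$. Let
$\sigma:\tilde X\to X$ be a resolution whose exceptional locus is a normal
crossing divisor with smooth components $D_i$, and write
$K_{\tilde X}=\sigma^*K_X+\sum a_iD_i$. Let $D_J^0$ be the set of points which
lie on $D_i$ exactly for $i\in J$. With $E$ the Hodge--Deligne polynomial and
$\mathbb{L}=E(\mathbb{A}^1)$, one sets
$$E_{st}(X)=\sum_J E(D_J^0)\prod_{i\in J}
\frac{\mathbb{L}-1}{\mathbb{L}^{a_i+1}-1}.$$
If everything is defined over a number field, then at a good place with residue
field $\ff_q$ we have the \emph{stringy point count}
\begin{equation}\label{Sq}
S_q(X)=\sum_J \#D_J^0(\ff_q)\prod_{i\in J}\frac{q-1}{q^{a_i+1}-1}.
\end{equation}

Batyrev asked whether $E_{st}$ is a polynomial for GIT quotients of linear
representations. Kiem \cite{Kie} gave a negative answer using the deepest
singularity of the moduli space of rank 2 bundles in genus 3; see \cite{KL} for
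all genera and \cite{GWZ} for $p$-adic integrals on general quotients. Satriano
and Usatine \cite{SU} used the same moduli space to disprove the non-negativity
of stringy Hodge numbers. So for reductive quotients $E_{st}$ does not in
general count cohomology classes. According to Batyrev and Tschinkel \cite{BT2},
who extend the conjectures of Manin and Peyre \cite{FMT, Pey} to singular
varieties, it should govern the number of rational points.

\medskip\noindent
{\bf Question}: Let $X$ be a GIT quotient of a linear representation which is
Fano with terminal singularities. Is the number of rational points of
anticanonical height at most $B$, in a suitable open set, asymptotic to
$cB(\log B)^{\rho-1}$, where $\rho$ is the rank of the class group? Is $c$ a
fixed multiple of the Tamagawa volume, whose local factors are given by
$S_q(X)$?
\medskip

For large multiplicities we answer the first part positively and determine $c$.
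The answer to the second part is no.

Let $k$ be a number field with ring of adeles $\A$. Let $W_j$ be finitely many
$k$-vector spaces, of dimensions $w_j\ge1$. Let $G$ be a connected reductive
subgroup of $\Gamma=\prod_j GL(W_j)$, and put $V=\bigoplus_j W_j^{\oplus m_j}$.
We assume throughout that
\begin{itemize}
\item the maximal split central torus of $G$ acts on each $W_j$ by scalars
(this is automatic when the $W_j$ are irreducible);
\item $k[V]^G=k$;
\item $m_j>w_j$ for all $j$.
\end{itemize}
Let $\chi=\Det_V$, and let $X=V\git_\chi G$, a projective variety. Let
$V^0\subset V$ be the open set where, for every $j$, the $m_j$ vectors span
$W_j$. Its image $U\subset X$ is smooth and open.

Fix an anticanonical height $H$, and let $\omega$ be the associated Tamagawa
measure on $U(\A)$ (see \S4). Let $\rho$ be the rank of $\Hom_k(G,\gm)$ and
$\alpha$ the effective cone constant (see \S2). For $b\in\Br U/\Br k$ we have
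the Euler product
$$\omega_b=\int_{U(\A)}\exp\Big(2\pi i\sum_v\inv_v b(y_v)\Big)\,d\omega(y).$$
Put $N(B)=\#\{y\in U(k): H(y)\le B\}$.

\begin{theorem}\label{theorem}
{\rm (1)} $X$ is a log-terminal Fano variety. There is an integer $n_1$,
depending only on $G\subset\Gamma$, such that $X$ is terminal whenever
$m_j\ge w_j+n_1$ for all $j$.

{\rm (2)} The group $\Br U/\Br k$ is isomorphic to the finite group $\Pic G$.
If $X$ is terminal, the $\omega_b$ converge absolutely, their sum is positive,
and
$$N(B)\sim\alpha\Big(\sum_{b\in\Br U/\Br k}\omega_b\Big)B(\log B)^{\rho-1}.$$
Up to the convergence factor, the local factor of $\omega_0$ is $q^{-d}S_q(X)$
at almost all places. The formula is unchanged if a thin set is removed from
$U(k)$.

{\rm (3)} If $X$ is not terminal, then $N(B)/B(\log B)^{\rho-1}\to\infty$. If
$X$ is canonical and has $\kappa$ crepant prime divisors over $k$, then
$N(B)=O(B(\log B)^{\rho+\kappa-1})$.
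\end{theorem}

The theorem covers the anticanonical moduli spaces of acyclic quivers with
enough parallel arrows, with no coprimality condition on the dimension vector.
It also covers
$$X_{r,g}=\pp(sl(r)^g)\git SL(r),$$
the projectivization of the deepest singularity of the moduli space of rank $r$
bundles with trivial determinant on a curve of genus $g$. Here each point of
$U(k)$ determines a $PGL(r)$-torsor, that is, a central simple algebra of degree
$r$. The algebra splits exactly when the point is represented by matrices over
$k$.

\begin{corollary}\label{corollary}
Let $r\ge2$ and $g\ge r^2+r-1$. Then $X_{r,g}$ is terminal and
$$N(B)\sim\frac{1}{g(r^2-1)}\Big(\sum_{b\in\zz/r}\omega_b\Big)B.$$
Every central simple algebra of degree $r$ over $k$ occurs for a positive
proportion of the points. For $r=2$ and $k=\qq$, the ratio $\omega_1/\omega_0$
agrees, up to finitely many local factors, with
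$$\frac{\zeta(g/2)\,\zeta(g-2)}{\zeta(g/2-1)\,\zeta(g-1)}.$$
In this case the quotient of the leading constant by $\omega_0$ depends on the
choice of height.
\end{corollary}

When $G$ is a torus, $X$ is toric and Manin's conjecture is due to Batyrev and
Tschinkel \cite{BT1, BT2}. When $G=GL(W)$, $X$ is a Grassmannian
\cite{Sch, FMT}. The closest earlier work on a singular nonabelian quotient is
that of Eskin and Katznelson \cite{EK}, who counted integral singular symmetric
matrices; this is the case of orthogonal groups. Gorodnik and Oh \cite{GO} treat
homogeneous spaces whose stabilizer is semisimple and maximal. For finite groups
the problem is tied to Malle's conjecture \cite{DY}, and Loughran and Santens
\cite{LS} proposed leading constants there which involve partially ramified
Brauer classes. Theorem \ref{theorem} gives a constant of that kind for connected
groups.

We use the unfolding of Siegel and Weil. Summing Tamagawa numbers over torsors
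by means of Kottwitz's exact sequence is an idea of Borovoi and Rudnick
\cite{BR}. In a similar way Saito \cite{Sai} wrote prehomogeneous zeta functions
as finite sums of Euler products. The difficulty here is that infinitely many
torsors can each carry a positive proportion of the points. We deal with it by an
upper bound which is uniform in the torsor (Proposition \ref{uniform}).

That bound needs $m_j>w_j$. We prove nothing about small multiplicities, and we
do not obtain an asymptotic formula in the non-terminal case. The method also
does not reach the moduli space of bundles itself.

In \S2 we describe the quotient and in \S3 we bound its discrepancies. Heights
and measures are set up in \S4. In \S\S5,6,7 we count points. We prove
Theorem \ref{theorem} and Corollary \ref{corollary} in \S8.

\section{The quotient}

Fix bases, and view $x\in V$ as a family of $w_j\times m_j$ matrices $x_j$. Let
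$\Det_j$ be the determinant of $\Gamma$ on $W_j$, so that
$\chi=\prod\Det_j^{m_j}$ is a character of $\Gamma$. Let $k[V]_n$ be the space of
polynomials with $f(hx)=\chi(h)^nf(x)$ for $h\in G$. Then
$X=\mathrm{Proj}\bigoplus_n k[V]_n$ is normal, and $\pi:V^{ss}\to X$ is a good
quotient.

A \emph{Pl\"ucker product} is a polynomial $p=\prod p_j^{m_j}\in k[V]_1$, where
$p_j$ is a maximal minor of $x_j$. The affine open sets $V_p=\{p\ne0\}$ cover
$V^0$. After reordering the columns, a point of $V_p$ is uniquely
\begin{equation}\label{chart}
x_j=l_j\,(I,u_j),\qquad l=(l_j)\in\Gamma,\quad u=(u_j)\in\mathbb{A}^M.
\end{equation}
Hence $X_p=Y\times\mathbb{A}^M$, where $Y=G\backslash\Gamma$ is smooth and
affine. So $U=\bigcup X_p$ is smooth, $\pi^{-1}(U)=V^0$, and $V^0\to U$ is a
$G$-torsor.

Fix $n$ such that $k[V]_n$ generates $\bigoplus_i k[V]_{in}$. Fix a finite
spanning set $\{f_i\}$ of $k[V]_n$ which contains $p^n$ for every Pl\"ucker
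product $p$. Let $dx$ and $dh$ be invariant volume forms on $V$ and $G$, defined
over $k$.

\begin{lemma}\label{fano}
$X\setminus U$ has codimension at least $2$. For $f\in k[V]_n$, the form
$\Omega_f=(dx/dh)^{\otimes n}/f$ generates $nK_X$ on $X_f$. In particular
$-nK_X$ is very ample.
\end{lemma}
\begin{proof}
$V\setminus V^0$ has codimension $\min(m_j-w_j+1)\ge2$. A divisor of $X$ is
principal near its generic point and $\pi$ is surjective, so its preimage
contains a divisor. This proves the first claim. Since $G$ acts on $dx$ by
$\chi$, the form $\Omega_f$ descends to $U\cap X_f$, where it has no zeros.
\end{proof}

Let $\mathfrak{a}=\Hom(\Hom_k(G,\gm),\rr)$, with the Lebesgue measure $d\lambda$
normalized by the dual lattice. The split central torus acts faithfully, so the
$\Det_j$ span $\Hom_k(G,\gm)\otimes\qq$. No nontrivial product of the $\Det_j$
with non-negative exponents is trivial on $G$, since it would give a nonconstant
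invariant. So there is $\lambda_0\in\mathfrak{a}$ with
$\langle\lambda_0,\Det_j\rangle>0$ for all $j$ and
$\langle\lambda_0,\chi\rangle=1$, and
$$P=\{\beta\in\mathfrak{a}:\ \langle\beta,\chi\rangle=1,\
\langle\beta,\Det_j\rangle\ge0\ \text{for all } j\}$$
is a compact polytope of dimension $\rho-1$. We put $\alpha=\int_Pd\beta$, where
$d\beta\,d\chi=d\lambda$. The class group of $X$ is $\Pic U=\Hom_k(G,\gm)$, and
the $\Det_j$ generate its effective cone. Thus $\alpha$ is Peyre's constant.

Next we describe the rational points. For $z=Gl\in Y$ and $x\in V^0$ put
$[z,x]=\pi(lx)$. This makes $Y\times V^0\to U$ a $\Gamma$-torsor, with
$[zl,x]=[z,lx]$. For $z\in Y(k)$, the stabilizer $G_z\subset\Gamma$ is an inner
form of $G$, and $\pi_z=[z,\cdot\,]:V^0\to U$ is a $G_z$-torsor. By Hilbert's
Theorem 90, $Y(k)/\Gamma(k)=H^1(k,G)$ and
\begin{equation}\label{decomp}
U(k)=\bigsqcup_{z\in Y(k)/\Gamma(k)}\pi_z(V^0(k)),\qquad
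\pi_z(V^0(k))=G_z(k)\backslash V^0(k).
\end{equation}
The piece indexed by $z$ consists of the points whose fiber in $V^0\to U$ has
class $z$.

\section{Canonical divisors}

Choose finitely many generators of $k[Y]=k[\Gamma]^G$. Choose $n_1\ge1$ such
that each generator is a polynomial in the matrix entries divided by
$\prod\Det_j^{n_1}$. In this section we work over $\bar k$.

\begin{proposition}\label{discr}
Let $E$ be a prime divisor over $X$ with center in $X\setminus U$ and discrepancy
$a(E)$. There are rational numbers $\nu_j\ge0$ with $\sum\nu_j\ge1/n_1$ such that
$$a(E)+1\ \ge\ \sum_j(m_j-w_j+1)\,\nu_j.$$
\end{proposition}
\begin{proof}
Let $F$ be the function field of $X$, and $\OO\subset F$ the valuation ring of
$\ord=\ord_E$. By semistable reduction (\cite{AHH}, Theorem A.8), the map
$\mathrm{Spec}\,\OO\to X$ lifts to a point $x\in V^{ss}(\OO')$, where $\OO'$ is a
discrete valuation ring over $\OO$ in a finite extension $F'$ of $F$. We extend
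$\ord$ to $F'$ with rational values.

For each $j$ choose a maximal minor of $x_j$ of least order. Let $p$ be the
resulting Pl\"ucker product, and write $x$ as in (\ref{chart}). The entries of
$l_j$ are integral, and so are those of $u_j$ by Cramer's rule. Put
$\nu_j=\ord\det l_j$. The point $(Gl,u)\in X_p(F)$ does not lie in $X_p(\OO)$,
because the center of $E$ is outside $U$. So some generator of $k[Y]$ has order
at most $-1$ at $Gl$. This gives $n_1\sum\nu_j\ge1$.

On $V_p$ we have $dx=p\,d^\times l\wedge du$, where $d^\times l$ is an invariant
form on $\Gamma$. Hence $dx/(p\,dh)$ is a constant multiple of
$\Omega_Y\wedge du$. Here $\Omega_Y=\bigwedge_i\xi_i(dl\,l^{-1})$, and the
$\xi_i$ are a basis of the linear forms on $\mathrm{Lie}\,\Gamma$ which vanish on
$\mathrm{Lie}\,G$. Choose $f\in k[V]_n$ with $f(x)$ a unit. Lemma \ref{fano}
gives
\begin{equation}\label{aE}
a(E)=\ord(\Omega_Y\wedge du)+\sum m_j\nu_j.
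\end{equation}

Let $\Lambda$ be the free $\OO'$-module of differentials of $F'$ with at most a
logarithmic pole. As we are in characteristic zero, it is generated by the
logarithmic differentials of $\OO$. So the order of a top form on $F$ with
respect to $\Lambda$ is its order along $E$ plus $1$.

Write $l_j=c\,T c'$, with $c,c'\in GL_{w_j}(\OO')$ and
$T=\mathrm{diag}(t_1,\dots,t_{w_j})$ integral. Then
$$c^{-1}(dl_j\,l_j^{-1})\,c=c^{-1}dc+dT\,T^{-1}+T(dc'\,c'^{-1})T^{-1}.$$
The diagonal entries of this matrix lie in $\Lambda$, and the other entries in
column $i$ lie in $t_i^{-1}\Lambda$. Thus a wedge product of distinct entries has
order at least $-(w_j-1)\nu_j$ with respect to $\Lambda$. The form $\Omega_Y$ is
an $\OO'$-linear combination of products over $j$ of such wedges, and the entries
of $du$ lie in $\Lambda$. Therefore
$$\ord(\Omega_Y\wedge du)+1\ge-\sum(w_j-1)\nu_j,$$
and (\ref{aE}) finishes the proof.
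\end{proof}

Together with Lemma \ref{fano}, this proves part (1) of Theorem \ref{theorem}.

\begin{corollary}\label{matrix}
$X_{r,g}$ is terminal for $g\ge r^2+r-1$.
\end{corollary}
\begin{proof}
Here $G=\gm\times PGL(r)$ and there is one summand, with $w=r^2-1$ and $m=g$. It
suffices to show that $\nu\ge1/r$ in the proof above.

Let $\bar x$ be the reduction of $x$. Let $e$ be the gcd of the degrees of the
homogeneous $SL(r)$-invariants which do not vanish at $\bar x$. Some ratio $\phi$
of products of these invariants has degree $e$, and $\phi(x)$ is a unit. The
function $(\det l)^e/\phi^w$ is $G$-invariant, so it lies in $F$. Hence $e\nu$ is
a positive integer, and it remains to show that $e\le r$.

Let $x'$ be a tuple with closed orbit and the same invariants as $\bar x$, and
let $\zeta$ be a primitive $e$-th root of unity. Then $\zeta x'$ has the same
invariants as well, so $\zeta x'=\gamma x'\gamma^{-1}$ for some $\gamma\in GL(r)$.
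Each matrix of $x'$ maps the generalized $\mu$-eigenspace of $\gamma$ into the
generalized $\zeta\mu$-eigenspace. If $e>r$, every product of $r$ of these
matrices vanishes. This contradicts the semistability of $x'$.
\end{proof}

\section{Heights and measures}

Normalize the absolute values of $k$ so that the product formula holds. Choose
positive continuous functions $\eta_v$ on $X(k_v)$, equal to $1$ for almost all
$v$. The anticanonical height is
$$H(y)=\prod_v\eta_v(y)\max_i|f_i(y)|_v^{1/n}.$$
Every adelic metric on $-K_X$ gives a height of this form.

The functions $F_i(Gl,x)=\chi(l)^{-n}f_i(lx)$ are regular on $Y\times V$ and have
no common zero on $Y\times V^0$. For $z\in Y(\A)$ and $x\in V^0(\A)$ put
$$\|z,x\|=\prod_v\eta_v([z_v,x_v])\max_i|F_i(z_v,x_v)|_v^{1/n}.$$
This is continuous and positive, and equals $H([z,x])$ at rational points. It
satisfies
\begin{equation}\label{equiv}
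\|z,lx\|=|\chi(l)|\,\|zl,x\|\qquad\text{for } l\in\Gamma(\A).
\end{equation}

To measure closeness to $X\setminus U$ we use the continuous function
$$\Delta(y)=\prod_v\Delta_v(y_v),\qquad
\Delta_v=\Big(\frac{\max_i|f_i|_v}{\max_p|p^n|_v}\Big)^{1/n}\ge1$$
on $U(\A)$. Each $\Delta_v$ is proper on $U(k_v)$. For almost all $v$ it equals
$1$ on $U(\OO_v)$ and is at least $q_v^{1/n}$ elsewhere. So the sets
$\{\Delta\le R\}$ are compact.

Let $x^0\in V^0(k)$ be given by $x^0_j=(I,0)$, and put $\delta(z)=\|z,x^0\|$.

\begin{lemma}\label{compare}
Let $\K\subset V^0(\A)$ be compact. Uniformly for $z\in Y(\A)$ and $x\in\K$,
$$\|z,x\|\asymp\delta(z)\asymp\Delta([z,x]).$$
In particular $\delta$ is bounded below by a positive constant.
\end{lemma}
\begin{proof}
The group $\Gamma'=\prod GL(m_j)$ acts on $V$ on the right. It commutes with
$\Gamma$, so it acts algebraically on the span of the $F_i$. The orbit map
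$\Gamma'(\A)\to V^0(\A)$ of $x^0$ is open and surjective. Hence $\K\subset x^0\K'$
for a compact set $\K'\subset\Gamma'(\A)$, which gives the first comparison.

When $f_i=p^n$ we have $F_i(z,x)=p(x)^n$. So on all of $Y(\A)\times V^0(\A)$,
\begin{equation}\label{pluecker}
\|z,x\|\asymp\Delta([z,x])\prod_v\max_p|p(x_v)|_v.
\end{equation}
The last product is bounded above and below on $\K$.
\end{proof}

The local measure $\omega_v$ on $U(k_v)$ is given on $X_f$ by
$$\omega_v=|\Omega_f|_v^{1/n}\,\big(|f|_v/\max_i|f_i|_v\big)^{1/n}\,\eta_v^{-1}.$$
Let $L(s)=\prod L_v(s)$ be the Artin L-function of the Galois module
$\Hom(G_{\bar k},\gm)=\Pic U_{\bar k}$, with $L_v=1$ at the infinite places. Put
$L^*=\lim_{s\to1}(s-1)^\rho L(s)$, and let $d_k$ be the discriminant of $k$. The
Tamagawa measure on $U(\A)$ is
$$\omega=L^*\,|d_k|^{-d/2}\prod_vL_v(1)^{-1}\omega_v.$$
The product of the $L_v(1)^{-1}\omega_v(U(\OO_v))$ converges absolutely. Indeed,
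$\#U(\ff_q)=\#V^0(\ff_q)/\#G(\ff_q)$ by Lang's theorem, and $V\setminus V^0$ has
codimension at least $2$.

We give $V(\A)$ and $G_z(\A)$ their Tamagawa measures. We write $G_z(\A)^1$ for
the kernel of the natural map $G_z(\A)\to\mathfrak{a}$, and
$\tau(G_z)=\vol(G_z(k)\backslash G_z(\A)^1)$ for the Tamagawa number.

For $z\in Y(k)$ let $U_z=\pi_z(V^0(\A))$. By Lang's theorem and Hensel's lemma,
$\pi_z$ maps $V^0(\OO_v)$ onto $U(\OO_v)$ for almost all $v$. So $\pi_z$ is open
on adelic points, and $U_z$ is the open and closed set of adelic points whose
local torsor classes are those of $z$.

The map $(l,x)\mapsto(lx,x)$ is a closed immersion of $\Gamma\times V^0$ in
$V^0\times V^0$. Hence $\Gamma(\A)$ and $G_z(\A)$ act properly on $V^0(\A)$. For
$\varphi\in C_c(V^0(\A))$ define $\varphi^\flat\in C_c(U_z)$ by
$$\varphi^\flat([z,x])=\int_{G_z(\A)}\varphi(h^{-1}x)\,dh.$$
Every $\psi\in C_c(U_z)$ is of this form: take $\varphi_1\ge0$ with
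$\varphi_1^\flat>0$ on the support of $\psi$, and put
$\varphi=\varphi_1\cdot(\psi/\varphi_1^\flat)\circ\pi_z$.

Write $z=Gl$ with $l\in\Gamma(\bar k)$ and $\chi(l)=1$. Then $l$ preserves $dx$
and carries $dh$ to a $k$-rational invariant form on $G_z$. The convergence
factors of $G_z$ and $U$ cancel, so Fubini's theorem gives
\begin{equation}\label{fubini}
\int_{U_z}\varphi^\flat\,d\omega=\int_{V^0(\A)}\varphi(x)\,\|z,x\|^{-1}dx.
\end{equation}

Let $U(\A)^{\Br}$ be the set of $y\in U(\A)$ with $\sum_v\inv_vb(y_v)=0$ for all
$b\in\Br U$.

\begin{proposition}\label{brauer}
We have $\Br U=\Br k\oplus\Pic G$, and
$$\sum_{z\in Y(k)/\Gamma(k)}\tau(G_z)\,\one_{U_z}=|\Pic G|\cdot\one_{U(\A)^{\Br}}.$$
A compact subset of $U(\A)$ meets $U_z$ for only finitely many classes $z$.
\end{proposition}
\begin{proof}
We use three known facts.

(a) $\Pic G$ is the group of central extensions of $G$ by $\gm$. Sending an
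extension to the obstruction to lifting the torsor $V^0\to U$ gives an exact
sequence $\Pic V^0\to\Pic G\to\Br U\to\Br V^0$ (\cite{San}, Proposition 6.10;
\cite{BD}, Theorem 2.8).

(b) A family of classes in $H^1(k_v,G)$, almost all trivial, comes from
$H^1(k,G)$ if and only if, for each element of $\Pic G$, the invariants of the
local obstructions add up to zero (\cite{Ko1}, Proposition 2.6; \cite{CX},
Theorem 3.1).

(c) $\tau(G)=|\Pic G|/|\ker^1(k,G)|$, where $\ker^1(k,G)$ is the finite set of
locally trivial classes in $H^1(k,G)$ (\cite{San}, Th\'eor\`eme 10.1, with
\cite{Ko2, Che}). The order of $\Pic G$ is unchanged by inner twisting.

By purity, $\Pic V^0=0$ and $\Br V^0=\Br k$. So (a) gives the first claim, and
(b) shows that $U(\A)^{\Br}$ is the union of the $U_z$. Two of the $U_z$ are
either equal or disjoint. By twisting, the number of classes $z'$ with
$U_{z'}=U_z$ is $|\ker^1(k,G_z)|$, and this number is therefore the same for all
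such $z'$. The formula now follows from (c).

On a compact set the local classes are trivial outside a fixed finite set of
places. Each $H^1(k_v,G)$ is finite, which gives the last claim.
\end{proof}

\section{Lattice points}

For $l\in\Gamma(\A)$ and a function $\varphi$ on $V(\A)$ or on $V^0(\A)$, put
$$\Theta(l,\varphi)=|\chi(l)|^{-1}\sum_{x\in V^0(k)}\varphi(l^{-1}x).$$
We sum only over spanning tuples. Because of this, the count is bounded by the
volume however skew the lattice is.

\begin{lemma}\label{span}
Let $\K\subset V(\A)$ be compact. There is $C>0$ such that
$$\#(V^0(k)\cap l\K)\le C|\chi(l)|\qquad\text{for all } l\in\Gamma(\A).$$
The set on the left is empty unless $|\Det_j(l)|\ge1/C$ for every $j$.
\end{lemma}
\begin{proof}
Fix $j$. Let $D\subset W_j(\A)$ be a compact set containing the columns of $x_j$
for all $x\in\K$. If $V^0(k)\cap l\K$ is not empty, then $W_j(k)\cap l_jD$
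contains a basis $e_1,\dots,e_{w_j}$.

Let $\mathfrak{F}\subset\A$ be a relatively compact fundamental domain for $k$.
Then $Q=\sum\mathfrak{F}e_i$ is a fundamental domain for $W_j(k)$, of volume $1$.
The sets $e+Q$ with $e\in W_j(k)\cap l_jD$ are disjoint. They lie in $l_jD'$,
where $D'=D+\overline{\mathfrak{F}}D+\dots+\overline{\mathfrak{F}}D$ is compact
and independent of $l$. Hence
$$1\le\#(W_j(k)\cap l_jD)\le\vol(D')\,|\Det_j(l)|.$$
This gives the second claim. For the first, raise the inequality to the power
$m_j$ and multiply over $j$.
\end{proof}

\begin{lemma}\label{sieve}
Let $t\in\Gamma(\A)$ act on $W_j$ by a real number $t_j>0$ at the infinite places
and trivially at the finite ones. If $\varphi\in C_c(V^0(\A))$ and all
$t_j\to\infty$, then $\Theta(t,\varphi)\to\int\varphi\,dx$.
\end{lemma}
\begin{proof}
By Lemma \ref{span} and uniform approximation, we may assume that
$\varphi=\varphi_\infty\prod\one_{\K_v}$. Here $\varphi_\infty\ge0$, the $\K_v$
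are compact and open, and $\K_v=V^0(\OO_v)$ outside a finite set $\Sigma_0$.

For a finite set $\Sigma\supset\Sigma_0$, define $\varphi_\Sigma\in C_c(V(\A))$ by
replacing $\K_v$ with $V(\OO_v)$ for $v\notin\Sigma$. Rational points in its
support lie in $V^0(k)$, because $\varphi_\infty$ is supported in $V^0$. So
$\Theta(t,\varphi_\Sigma)$ is a Riemann sum, and it tends to
$\int\varphi_\Sigma\,dx$. These integrals tend to $\int\varphi\,dx$ as $\Sigma$
grows.

Suppose $x$ is counted by $\varphi_\Sigma$ and not by $\varphi$. Then for some
$j$ and some $v\notin\Sigma$, the columns of $x_j$ lie in one of the at most
$2q_v^{w_j-1}$ sublattices of index $q_v$ in $W_j(\OO_v)$. Apply Lemma \ref{span}
to the support of $\varphi_{\Sigma_0}$ and to $l=t\,l_v$, where $l_v$ maps
$W_j(\OO_v)$ onto the sublattice. We get
$$0\le\Theta(t,\varphi_\Sigma)-\Theta(t,\varphi)\ll
\sum_j\sum_{v\notin\Sigma}q_v^{w_j-1-m_j}\ll\sum_{v\notin\Sigma}q_v^{-2},$$
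uniformly in $t$. This tends to zero as $\Sigma$ grows.
\end{proof}

\section{One torsor}

Fix $z\in Y(k)$. For a function $\psi$ on $U_z$, let $N_z(\psi,B)$ be the sum of
$\psi(y)$ over the $y\in\pi_z(V^0(k))$ with $H(y)\le B$. Since $G_z(k)$ acts
freely on $V^0(k)$, unfolding gives
\begin{equation}\label{unfold}
N_z(\varphi^\flat,B)=\int_{G_z(k)\backslash G_z(\A)}\
\sum_{x\in V^0(k),\ \|z,x\|\le B}\varphi(h^{-1}x)\,dh.
\end{equation}

\begin{proposition}\label{single}
For $\psi\in C_c(U_z)$,
$$\lim_{B\to\infty}\frac{N_z(\psi,B)}{B(\log B)^{\rho-1}}
=\alpha\,\tau(G_z)\int\psi\,d\omega.$$
\end{proposition}
\begin{proof}
Write $\psi=\varphi^\flat$. The split central torus of $G$ is central in $\Gamma$,
so it lies in $G_z$. Its positive real points give a section
$\lambda\mapsto t(\lambda)$ of $G_z(\A)\to\mathfrak{a}$. Write
$$h=t(\lambda)h_1,\qquad h_1\in G_z(\A)^1,\qquad
\lambda=\beta\log B+s\lambda_0,\qquad\langle\beta,\chi\rangle=1.$$
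Then $|\chi(h)|=Be^s$ and $d\lambda=(\log B)^{\rho-1}d\beta\,ds$. Let $\varphi_s$
be the product of $\varphi$ and the characteristic function of
$\{\|z,\cdot\,\|\le e^{-s}\}$. By (\ref{equiv}) and (\ref{unfold}),
$$\frac{N_z(\psi,B)}{B(\log B)^{\rho-1}}=
\int_{G_z(k)\backslash G_z(\A)^1}\iint e^s\,
\Theta(t(\lambda)h_1,\varphi_s)\,ds\,d\beta\,dh_1.$$

We check that dominated convergence applies. There is $s_0$ with $\varphi_s=0$ for
$s>s_0$. By Lemma \ref{span} the factor $\Theta$ is bounded, and it vanishes unless
$\langle\lambda,\Det_j\rangle\ge-\log C$ for all $j$. For $s\le s_0$ this forces
$\langle\beta,\Det_j\rangle\ge-C'/\log B$. So $\beta$ stays in a fixed compact set,
and the integrand tends to zero for $\beta\notin P$.

For $\beta$ in the interior of $P$, all the scalars $t_j(\lambda)$ tend to infinity.
For all but countably many $s$, the set $\{\|z,\cdot\,\|=e^{-s}\}$ has measure zero.
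For such $s$, Lemma \ref{sieve} applies to $\varphi_s(h_1^{-1}\cdot)$ by
approximation from above and below, so $\Theta$ tends to $\int\varphi_s\,dx$. The
limit is therefore
$$\alpha\,\tau(G_z)\iint e^s\varphi_s(x)\,ds\,dx
=\alpha\,\tau(G_z)\int\varphi(x)\,\|z,x\|^{-1}dx,$$
and we conclude by (\ref{fubini}).
\end{proof}

\section{All torsors}

The next bound allows us to sum over $z$ and to drop the assumption of compact
support.

\begin{proposition}\label{uniform}
There is a constant $C$ such that for all $z\in Y(k)$, all $B\ge2$ and all
$0\le R_1\le R_2\le\infty$,
$$N_z(\one_{R_1\le\Delta\le R_2},B)\ \le\ C\,\tau(G_z)\,
\omega\big(U_z\cap\{R_1/C\le\Delta\le CR_2\}\big)\,B(\log B)^{\rho-1}.$$
\end{proposition}
\begin{proof}
The quotient $\Gamma(\A)\backslash V^0(\A)$ is the adelic space of a product of
Grassmannians, so it is compact. Hence there is $\Phi\ge0$ in $C_c(V^0(\A))$ with
$\int_{\Gamma(\A)}\Phi(l^{-1}x)\,dl=1$ for all $x$. We fix $\Phi$ once and for all.
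The implied constants below are independent of $z$, $l$ and $B$.

Put $\Phi_l(x)=\Phi(l^{-1}x)$. The function $\Phi_l^\flat$ on $U_z$ depends only on
the coset $G_z(\A)l$, and
\begin{equation}\label{partition}
\int_{G_z(\A)\backslash\Gamma(\A)}\Phi_l^\flat\,dl=1\qquad\text{on } U_z.
\end{equation}
By (\ref{fubini}), (\ref{equiv}) and Lemma \ref{compare},
\begin{equation}\label{mass}
\int\Phi_l^\flat\,d\omega=\int\Phi(x)\,\|zl,x\|^{-1}dx\asymp\delta(zl)^{-1}.
\end{equation}

Now apply (\ref{unfold}) to $\Phi_l$. If $\Phi((hl)^{-1}x)\ne0$, then
$$\|z,x\|=|\chi(hl)|\,\|zl,(hl)^{-1}x\|\asymp|\chi(hl)|\,\delta(zl).$$
Put $s_j=\log|\Det_j(hl)|$ and $s=\sum m_js_j$. By Lemma \ref{span}, the integrand
of (\ref{unfold}) is $O(e^s)$. It vanishes unless
$$s_j\ge-c\ \text{ for all } j,\qquad s\le\log(B/\delta(zl))+c,$$
where $c$ is a constant. As $\delta$ is bounded below, all the $s_j$ are then
$O(\log B)$.

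The vector $(s_j)$ is a translate of a fixed injective linear function of the image
of $h$ in $\mathfrak{a}$. So for each value of $s$, the allowed part of the
corresponding hyperplane in $\mathfrak{a}$ has volume $O((\log B)^{\rho-1})$.
Integrating over $s$ and using (\ref{mass}), we get
\begin{equation}\label{key}
N_z(\Phi_l^\flat,B)\ll\tau(G_z)\,\frac{B(\log B)^{\rho-1}}{\delta(zl)}
\ll\tau(G_z)\,B(\log B)^{\rho-1}\int\Phi_l^\flat\,d\omega.
\end{equation}

By Lemma \ref{compare} there is $C_1$ such that
$C_1^{-1}\le\Delta/\delta(zl)\le C_1$ on the support of $\Phi_l^\flat$. Let $\psi$ be
the integral of $\Phi_l^\flat$ over the cosets with
$R_1/C_1\le\delta(zl)\le C_1R_2$. By (\ref{partition}),
$$\one_{R_1\le\Delta\le R_2}\le\psi\le\one_{R_1/C_1^2\le\Delta\le C_1^2R_2}
\qquad\text{on } U_z.$$
Integrating (\ref{key}) over the same cosets proves the proposition.
\end{proof}

We now sum over $z$, using (\ref{decomp}) and Proposition \ref{brauer}. Proposition
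\ref{single} gives, for $\psi\in C_c(U(\A))$,
\begin{equation}\label{equid}
\lim_{B\to\infty}\frac{1}{B(\log B)^{\rho-1}}\sum_{y\in U(k),\ H(y)\le B}\psi(y)
=\alpha\,|\Pic G|\int_{U(\A)^{\Br}}\psi\,d\omega.
\end{equation}
Proposition \ref{uniform} gives
\begin{multline}\label{tail}
\#\{y\in U(k):\ H(y)\le B,\ R_1\le\Delta(y)\le R_2\}\\
\ll\omega(R_1/C\le\Delta\le CR_2)\,B(\log B)^{\rho-1}.
\end{multline}

\section{The stringy Euler products}

Choose the resolution $\sigma$ over $k$ so that it is an isomorphism over $U$ and
$\tilde X\setminus U=\bigcup D_i$, with each $D_i$ smooth and irreducible over $k$.
By Lemma \ref{fano}, the $D_i$ are exceptional and $a_i\in\frac1n\zz$. By Proposition
\ref{discr}, $a_i>-1$. So every $\omega_v$ has finite total mass.

Call $v$ \emph{good} if it lies outside a sufficiently large finite set of places. At
a good place, $\omega_v$ is $\prod|t_i|^{a_i}dt$ on each residue disc of $\tilde X$,
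where the $t_i$ are local equations of the $D_i$. Since
$$\int_{|t|<1}|t|^a\,dt=\frac1q\cdot\frac{q-1}{q^{a+1}-1},$$
we obtain from (\ref{Sq})
$$\omega_v(U(k_v))=q^{-d}S_q(X),\qquad\omega_v(U(\OO_v))=q^{-d}\#U(\ff_q).$$
Write $S_q(X)=(1+\varepsilon_v)\,\#U(\ff_q)$.

\medskip\noindent
{\bf Proof of Theorem \ref{theorem}.} Part (1) was proved in \S3, and the Brauer group
was computed in Proposition \ref{brauer}.

Suppose $X$ is terminal. Then all $a_i\ge1/n$, so $\varepsilon_v=O(q^{-1-1/n})$ and
$\omega(U(\A))$ is finite. Hence $\omega(\Delta\ge R)\to0$ as $R\to\infty$. The sets
$\{\Delta\le R\}$ are compact, so (\ref{tail}) shows that (\ref{equid}) holds for every
bounded continuous $\psi$. Take $\psi=1$. By orthogonality of characters,
$$|\Pic G|\ \omega(U(\A)^{\Br})=\sum_b\omega_b.$$
This is positive, because each $U_z$ is open and nonempty.

Let $T\subset U(k)$ be thin. By \cite{Ser}, \S3.6, there are $c<1$ and infinitely many
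good places at which the reduction of $T\cap U(\OO_v)$ has at most $c\,\#U(\ff_q)$
elements. Take a finite set of these places. Consider the adelic points which, at each
of them, either are non-integral or reduce into the reduction of $T$. They form an open
and closed set containing $T$. Its relative measure is at most
$\prod(c+\varepsilon_v)$, which can be made arbitrarily small. By (\ref{equid}), $T$
contributes $o(B(\log B)^{\rho-1})$. This proves (2).

Suppose now that some $a_i\le0$. Let $k_i$ be the field of constants of $D_i$. By the
Lang--Weil estimate, $\varepsilon_v\gg1/q$ at the good places which split in $k_i$. So
$\sum\varepsilon_v=\infty$. Evaluation of Brauer classes maps $U(k_v)$ to the finite
group $\Hom(\Pic G,\qq/\zz)$. It is zero on $\pi(V^0(k_v))$, which contains $U(\OO_v)$
for good $v$. Write $\varepsilon_v=\sum_\theta\varepsilon_v(\theta)$ according to its
value $\theta$. Choose $\theta$ with $\sum_v\varepsilon_v(\theta)=\infty$, and let $e$ be
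the order of $\theta$.

Consider the adelic points which are non-integral with value $\theta$ at exactly $e$ good
places, are integral at the other good places, and lie in $\pi(V^0(k_v))$ at the bad
places. They belong to $U(\A)^{\Br}$. Their measure is a positive multiple of the $e$-th
elementary symmetric function of the $\varepsilon_v(\theta)$, which is infinite. So
(\ref{equid}) gives $N(B)/B(\log B)^{\rho-1}\to\infty$.

Finally, suppose $X$ is canonical. By (\ref{pluecker}) and the product formula,
$\Delta\ll H$ on $U(k)$. So (\ref{tail}) gives, with $s=1/\log B$,
$$\frac{N(B)}{B(\log B)^{\rho-1}}\ll\int\Delta^{-s}\,d\omega
\ll\prod_{v\ \mathrm{good}}(1+\varepsilon_vq_v^{-s/n}).$$
By Lang--Weil, $\varepsilon_v=\kappa_v/q+O(q^{-1-1/(2n)})$, where $\kappa_v$ counts the
places of degree one over $v$ in the fields $k_i$ with $a_i=0$. The product is therefore
$\ll\prod_{a_i=0}\zeta_{k_i}(1+s/n)\ll(\log B)^\kappa$. This proves (3).
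\hfill$\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{corollary}.} For $G=\gm\times PGL(r)$ we have $\rho=1$,
$\alpha=1/(g(r^2-1))$ and $\Pic G=\zz/r$. The asymptotic formula follows from Theorem
\ref{theorem} and Corollary \ref{matrix}. The set $H^1(k,G)$ classifies central simple
algebras of degree $r$. For each class $z$, Propositions \ref{single} and \ref{uniform}
give $N_z(1,B)\sim\alpha\,\tau(G_z)\,\omega(U_z)B$, and the constant is positive.

Let $r=2$ and $k=\qq$. Taking Gram matrices identifies $X$ with the projective variety of
symmetric $g\times g$ matrices of rank at most $3$, and $U$ with the locus of rank $3$. The
nonzero Brauer class is that of the corresponding conic.

Let $\mathcal{S}$ be the tautological bundle on $Gr(3,g)$. Let $\tilde X$ be the blow-up of
$\pp(\mathrm{Sym}^2\mathcal{S})$ along the locus of rank $1$; it is a bundle of spaces of
complete conics. Let $D_2$ be the exceptional divisor and $D_1$ the proper transform of the
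discriminant. If $\xi$ is the hyperplane class of $X$ and $\ell$ the Pl\"ucker class, then
$$3\xi=2\ell+D_1+2D_2,\qquad K_{\tilde X}=-(g-4)\ell-6\xi+2D_2.$$
Hence
\begin{equation}\label{conics}
K_{\tilde X}=\sigma^*K_X+(\tfrac g2-2)D_1+(g-2)D_2.
\end{equation}

Put $Q=q^2+q+1$. In a fiber over $Gr(3,g)$, the strata $U$, $D_1^0$, $D_2^0$, $D_{12}^0$
have $Qq^2(q-1)$, $Qq^2$, $Qq^2$, $Q(q+1)$ points respectively. Contact of order $e_i$ with
$D_i$ has weight $(q-1)x_i^{e_i}$, where $x_1=q^{1-g/2}$ and $x_2=q^{1-g}$. Thus
\begin{align}
\frac{S_q(X)}{\#U(\ff_q)}&=1+\frac{x_1}{1-x_1}+\frac{x_2}{1-x_2}
+\frac{(1-q^{-2})x_1x_2}{(1-x_1)(1-x_2)}\notag\\
&=\frac{1-q^{-3g/2}}{(1-q^{1-g/2})(1-q^{1-g})}.\label{untwisted}
\end{align}

In the usual charts on complete conics, the conic is $\langle1,t_2,t_1t_2\rangle$, where
$t_i$ is an equation of $D_i$. Its Brauer invariant is the Hilbert symbol $(-t_2,-t_1t_2)$.
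Over $D_i^0$ the symbol is $1$ when $e_i$ is even. When $e_i$ is odd, it is $1$ or $-1$
according as the residual binary form splits or not. The sum of these signs over the stratum
in one fiber is
$$Q\Big(\frac{q(q+1)}2-\frac{q(q-1)}2\Big)=Qq.$$
Over $D_{12}^0$ the symbol is $1$ if both $e_i$ are even, and averages to zero otherwise. So
for $\omega_1$ the expression (\ref{untwisted}) is replaced by
\begin{multline}\label{twisted}
1+\sum_{i=1,2}\frac{x_i/q+x_i^2}{1-x_i^2}
+\frac{(1-q^{-2})x_1^2x_2^2}{(1-x_1^2)(1-x_2^2)}
=\frac{1-q^{-3g/2}}{(1-q^{-g/2})(1-q^{2-g})}.
\end{multline}
Dividing (\ref{twisted}) by (\ref{untwisted}) gives the stated ratio of zeta values.

At each bad place, including the real one, the symbol takes both values on nonempty open
sets. By varying $\eta_v$ we can give the local factor of $\omega_1/\omega_0$ any value in
$(-1,1)$. The product of the good factors is nonzero, so $\alpha(1+\omega_1/\omega_0)$ depends
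on the height.
\hfill$\Box$

\begin{remark}
The rank 2 computation can be checked in three ways. First, the strata above have polynomial
point counts, so with $q=\mathbb{L}$,
$$E_{st}(X_{2,g})=\frac{(q^g-1)(q^g-q)(q^g-q^2)}{(q-1)(q^3-q)}\cdot
\frac{1-q^{-3g/2}}{(1-q^{1-g/2})(1-q^{1-g})}.$$
This function and its twisted version both satisfy Poincar\'e duality in dimension $3g-4$.

Second, at $s=g/2$ the denominators of (\ref{untwisted}) and (\ref{twisted}) give
$\zeta(s-1)\zeta(2s-1)$ and $\zeta(s)\zeta(2s-2)$. These are the two terms in the formula of
Ibukiyama and Saito \cite{IS} for the zeta function of ternary quadratic forms.

Third, for $g=4$ the divisor $D_1$ in (\ref{conics}) is crepant, so the bound $g\ge5$ in
Corollary \ref{corollary} is sharp for $r=2$. The bound $O(B\log B)$ of Theorem
\ref{theorem}(3) is then the order of growth found in \cite{EK} for singular symmetric
$4\times4$ matrices.
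\end{remark}

\end{document}
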